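\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}\newcommand{\p}{\partial}\newcommand{\n}{\mathbf n}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newtheorem{assumption}[theo]{Assumption}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\nopagebreak}

\title{Wave breaking and the lifespan of small solutions\\ to quasilinear wave equations on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

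\begin{document}
\maketitle

\begin{abstract}
We consider quasilinear wave equations $g^{\alpha\beta}(\p\phi)\,\p_\alpha\p_\beta\phi=0$ on a flat torus of any dimension $d\ge2$, with data equal to $\eps$ times a fixed smooth profile. Suppose that the null condition fails. For an open and dense set of profiles and all small $\eps$, we prove that the solution breaks at a time $\tau_*/\eps+O(\eps^{-1/4})$: its first derivatives remain $O(\eps)$ and its second derivatives blow up. The constant $\tau_*$ is given by the Radon transform of the profile. This is the periodic counterpart of the theorems of John, H\"ormander and Alinhac. It holds on the standard torus and on almost every torus, and it applies to irrotational isentropic gas flows. The data need not be close to a plane wave.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General presentation}

Does a weak sound wave break when it cannot escape to infinity, and if so, when? In one space dimension the answer goes back to Riemann and Lax \cite{Lax}, see also \cite{KM}. For compactly supported data in $\R^2$ and $\R^3$, John \cite{Jo} and H\"ormander \cite{Ho} bounded the lifespan from below in terms of the Radon transform of the data. Alinhac \cite{Al99} proved that this bound is sharp under a generic nondegeneracy condition. Breakdown for gas flows was obtained by Sideris \cite{Si}, and its mechanism was described by Christodoulou \cite{Ch}, see also \cite{Sp}. Klainerman, Wang, Yang and Yu \cite{KWYY} have recently shown that all small, nontrivial, compactly supported irrotational disturbances of a gas in $\R^3$ blow up. In this setting, waves with different directions separate and decay.

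On a torus nothing decays, and infinitely many plane waves cross each other about $1/\eps$ times before any of them steepens. Averaging theory \cite{JMR,Sch} shows that each wave obeys its own Burgers equation in the slow time $\tau=\eps t$, see also \cite{Mas}. This describes the solution for $\tau<\tau_*$, where $\tau_*$ is the first breaking time of these equations. It gives no upper bound for the lifespan, since the approximation fails while the solution is still smooth. The shock formation theorems that do not use decay require data close to one simple plane wave \cite{SHLW,LS}, or data with a large and specially shaped gradient \cite{BSV,SV}. To our knowledge, it was not known whether generic small periodic data blow up when $d\ge2$. We prove that they do, at the time predicted by averaging.

Our starting point is an observation of Coulombel and Williams in their study of the Mach stem equation \cite[Lemma 3.2 and Theorem 3.1]{CW}. When two nonresonant waves interact, the small divisor is bounded below by a negative power of the {\sl smaller} of the two frequencies. The loss of derivatives can thus be charged to the smoother wave, and the interaction behaves like a semilinear term. In our problem one wave is about to break and has no derivative to spare, while all the others are smooth. Lemma \ref{lemdiv} and Proposition \ref{proposc} adapt the observation to this situation. They let us compute the interactions to any order, up to the breaking time and slightly beyond it.

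One kind of interaction escapes this argument. Two smooth waves may create a pattern that travels with the steep front and corrugates it. Such {\sl glancing} terms do occur on the standard torus. Diffraction smooths them out as long as $\tau_*-\tau\gg\eps^{2/5}$, and afterwards we must solve a Goursat problem in a thin layer.

We borrow several other tools. The unfolding of the singularity by a change of variables and the good unknown are due to Alinhac \cite{Al99,Al89}. Absorbing negative powers of $\eps$ with very accurate approximate solutions is classical in geometric optics, see \cite{Gu}. Our last step is a short-time form of Christodoulou's scheme \cite{Ch}, in which the highest energies blow up at a rate independent of the number of derivatives and the lower ones remain bounded.

\subsection*{Notation}

Repeated indices are summed. We write $g(p;\nu,\nu')=g^{\alpha\beta}(p)\nu_\alpha\nu'_\beta$, $g(p;\nu)=g(p;\nu,\nu)$ and $g:Z=g^{\alpha\beta}Z_{\alpha\beta}$. The same notation is used for the linear part $g'(p):={\rm d}g(0)\cdot p$. The constants $c,C>0$ never depend on $\eps$, and $X\asymp Y$ means $cY\le X\le CY$.

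\subsection{The equations and main assumptions}

Let $\Gamma\subset\R^d$ be a lattice, $\T:=\R^d/\Gamma$ and $\Gamma^*:=\{k:\ k\cdot\Gamma\subset2\pi\Z\}$. We consider
\begin{equation}\label{eq}
\begin{cases}
g^{\alpha\beta}({\rm d}\phi)\,\p_\alpha\p_\beta\phi=0\,, & t\ge0\,,\ x\in\T\,,\\
(\phi,\p_t\phi)|_{t=0}=\eps\,(\phi_0,\phi_1)+O(\eps^2)\,.
\end{cases}
\end{equation}
Here ${\rm d}\phi$ is the space-time differential, $g$ is symmetric and smooth near $0$, and $g(0)={\rm diag}(1,-1,\dots,-1)$. The functions $\phi_0,\phi_1$ are real and smooth, and the $O(\eps^2)$ term is measured in every $C^j(\T)$. We may assume that $\phi_0$ has mean zero. We let $T_\eps$ denote the lifespan of the smooth solution. Recall that this solution continues as long as ${\rm d}\phi$ stays small and $\p^2\phi$ stays bounded \cite[Chapter 2]{Ma}.

\begin{assumption}[Small divisors]\label{A1}
Some positive multiple $\mathsf G$ of the Gram matrix of a basis of $\Gamma^*$ has the following property. For every $n$ there are $c,A>0$ such that, if a polynomial $P$ of degree at most $n$ in the entries of $\mathsf G$ has integer coefficients bounded by $h\ge1$, then $P(\mathsf G)=0$ or $|P(\mathsf G)|\ge c\,h^{-A}$.
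\end{assumption}

By Liouville's inequality this holds when $\mathsf G$ has algebraic entries, in particular for $\Gamma=\Z^d$. It also holds for almost every lattice. Indeed, for $P\neq0$ the set $\{|P|\le\delta\}$ has measure $O(\delta^{1/n})$ in a fixed ball, and the Borel--Cantelli lemma applies.

Let $\Omega:=\{k/|k|:\ k\in\Gamma^*\setminus\{0\}\}$. The solution to the linear wave equation with data $(\phi_0,\phi_1)$ is
\[
\bar\phi_1\,t+\sum_{\omega\in\Omega}F_\omega(\omega\cdot x-t)\,,\qquad
F_\omega''=\tfrac12\,\p_\theta\,\mathcal R_\omega(\omega\cdot\nabla\phi_0-\phi_1)\,.
\]
Here $\bar\phi_1$ is the mean of $\phi_1$, and $\mathcal R_\omega f(\theta)$ is the mean of $f$ on the closed hypersurface $\{\omega\cdot x=\theta\}$ of $\T$. Each $F_\omega$ has mean zero and period $2\pi/|k_\omega|$, where $k_\omega$ is the shortest vector of $\Gamma^*$ with direction $\omega$. With $\hat\omega:=(-1,\omega)$, we set
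\begin{equation}\label{taustar}
\gamma(\omega):=g'(\hat\omega;\hat\omega)\,,\qquad
\frac1{\tau_*}:=\max_{\omega\in\Omega,\ \theta\in\R}\ \frac12\,\gamma(\omega)\,F''_\omega(\theta)\,.
\end{equation}
The maximum exists because $\|F''_\omega\|_{L^\infty}\to0$ as $|k_\omega|\to\infty$.

\begin{assumption}[Nondegeneracy]\label{A2}
The maximum in \eqref{taustar} is positive. It is attained for one direction $\omega_*$ and at one point $\theta_*$ modulo $2\pi/|k_{\omega_*}|$, and $F^{(4)}_{\omega_*}(\theta_*)\neq0$.
\end{assumption}

This is the analogue of the condition in \cite{Al99}, and it is open in $C^\infty(\T)^2$. It is dense as soon as the null condition fails, that is, $\gamma\not\equiv0$. To see this, note that $\Omega$ is dense in the sphere, so there is a maximizer $(\omega_*,\theta_*)$ with $\gamma(\omega_*)\neq0$. Then add a small positive multiple of $\cos(|k_{\omega_*}|(\theta-\theta_*))$ to $\gamma(\omega_*)F''_{\omega_*}$.

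\subsection{Main result}

\begin{theo}\label{main}
Let Assumptions \ref{A1} and \ref{A2} hold. Then for all sufficiently small $\eps>0$ the lifespan of the solution to \eqref{eq} is finite, and
\[
\eps\,T_\eps=\tau_*+O(\eps^{3/4})\,.
\]
Moreover $|{\rm d}\phi|\le C\eps$ on $[0,T_\eps)\times\T$, and $\|\p^2\phi(t)\|_{L^\infty}\asymp(T_\eps-t)^{-1}$ for $0<T_\eps-t\le c/\eps$.
\end{theo}

The theorem does not cover the exceptional data for which the maximum \eqref{taustar} is degenerate or is attained several times, as happens under reflection symmetries.

Part I constructs approximate solutions. Section \ref{s2} sets up the equations and the leading profile, Section \ref{s3} solves three linear problems, and Section \ref{s4} builds the correctors. Part II deals with the exact solution. The Euler equations are discussed in Appendix \ref{appA}.

\part{Approximate solutions}

\section{Construction of approximate solutions: the leading profile}\label{s2}

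\subsection{The unfolded equations}

After a rotation and a translation, $\omega_*=e_1$ and $\theta_*=0$. We set $k_*:=k_{\omega_*}$ and $\Theta:=2\pi/|k_*|$. From now on we use the coordinates $t$, $\xi:=x_1-t$, $y:=(x_2,\dots,x_d)$, and we write $z:=(t,y)$. Then
\[
g(0;(\sigma,k_1,\eta))=\sigma^2-2\sigma k_1-|\eta|^2\,,\qquad
\Box=\Box_z-2\,\p_t\p_\xi\,,\qquad \Box_z:=\p_t^2-\Delta_y\,.
\]
Let $\ell(p):=g'(p;{\rm d}\xi)$, $\gamma:=\ell({\rm d}\xi)=\gamma(\omega_*)$ and $\gamma_0:=\ell({\rm d}t)$. With $\tau=\eps t$, we define
\[
a:=F'_{\omega_*}\,,\quad b:=\tfrac12\gamma\,a'\,,\quad
h_0:=\theta-\tfrac\tau2\big(\gamma\,a(\theta)+\gamma_0\bar\phi_1\big)\,,\quad
J_0:=\p_\theta h_0=1-\tau\,b(\theta)\,.
\]
The function $b$ has a unique and nondegenerate maximum $b(0)=1/\tau_*$ modulo $\Theta$. We fix $\theta_0\in(0,\Theta/2)$ such that $b>0$ on $[-\theta_0,\theta_0]$.

An {\sl ansatz} consists of a function $B(z,\xi)$, which carries the smooth waves, and four functions $H,v,\chi,q$ of $t$ and $(\theta,y)\in\T$. We set
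\[
h:=h_0+H\,,\quad J:=\p_\theta h\,,\quad N:={\rm d}\xi-{\rm d}_zh\,,\quad N_0:={\rm d}\xi-{\rm d}_zh_0\,,
\]
\[
p:={\rm d}B+{\rm d}_z\chi+H\,{\rm d}_zv+v\,N_0\,,\qquad
Z:=\p^2B+\p_z^2\chi+H\,\p_z^2v+N_0\otimes{\rm d}_zv+{\rm d}_zv\otimes N_0\,,
\]
where the derivatives of $B$ are evaluated at $\xi=h$. The {\sl residuals} of the ansatz are
\begin{equation}\label{res}
R_1:=g(p;N)-J\,q\,,\qquad R_2:=g(p):Z+q\,\p_\theta v\,,\qquad
R_3:=\p_\theta\chi-J_0\,v+H\,\p_\theta v\,.
\end{equation}
These make sense whatever the sign of $J$. As long as $J>0$, the relation $\xi=h(z,\theta)$ is a change of variables on $\T$, and we define
\[
\phi^{\rm app}(z,h):=B(z,h)+\chi+v\,H\,.
\]
The differential in the variables $(z,\xi)$ is $D={\rm d}_z+J^{-1}N\,\p_\theta$. Since $h_0$ is affine in $z$, and since $\p_\theta p=J\,\p_\xi{\rm d}B+J\,{\rm d}_zv+N\,\p_\theta v+{\rm d}_zR_3$, we find
\begin{equation}\label{ident}
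\begin{gathered}
D\phi^{\rm app}=p+J^{-1}R_3\,N\,,\qquad Dp=Z+J^{-1}N\otimes(N\,\p_\theta v+{\rm d}_zR_3)\,,\\
g(p):Dp=R_2+J^{-1}\big(R_1\,\p_\theta v+g(p;N,{\rm d}_zR_3)\big)\,.
\end{gathered}
\end{equation}
Hence $\phi^{\rm app}$ solves the equation when the residuals vanish. The unknown $q$ allows the level sets of $\theta$ to be slightly noncharacteristic, which we shall need for the glancing terms. Finally, $R_0$ denotes the Cauchy data of $\phi^{\rm app}-\phi$ at $t=0$.

\subsection{Frequencies and classes of profiles}

Let $\cK$ be the set of $\nu=(\sigma,k)\in\R\times\Gamma^*$ such that $g(0;\nu)=0$, that is, $\sigma=k_1\pm|k|$. A {\sl word} of length $n$ is an element $\n$ of $\cK^n$. Its size $|\n|$ is one plus the largest norm of its letters. Its frequency $\nu_\n=(\sigma,k)=(\sigma,k_1,\eta)$ is the sum of its letters. The word is called
\[
\text{{\sl oscillating} if }\sigma\ne0\,,\qquad
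\text{{\sl glancing} if }\sigma=0\,,\ \eta\neq0\,,\qquad
\text{{\sl planar} if }\sigma=0\,,\ \eta=0\,.
\]
For instance, if $\Gamma^*=\Z^2$, the letters $(1+\sqrt2,1,1)$ and $(-1-\sqrt2,-1,1)$ form a glancing word. The values of $\eta$ form a lattice, so $|\eta|\ge c$ when $\eta\ne0$. Two vectors of $\Gamma^*$ with the same $\eta$ differ by an element of $\Z k_*$.

The next lemma is our version of \cite[Lemma 3.2]{CW}. The integer $l$ stands for the frequency of the steep wave, and the bound does not depend on it.

\begin{lem}\label{lemdiv}
For each $n$ there are $c,A>0$ such that, for all words of length $n$ and all $l\in\Z$, each of the numbers $\sigma$ and $g(0;(\sigma,k+lk_*))$ either vanishes or has modulus at least $c\,|\n|^{-A}$.
\end{lem}

\begin{proof}
If $k^1,\dots,k^n$ are the spatial parts of the letters, then $|k_*|\,\sigma=k_*\cdot k+\sum_j\pm|k_*|\,|k^j|$. Up to a fixed factor, the $2^n$ numbers obtained by varying the signs are the roots of a monic polynomial. Its coefficients are integer polynomials in $\mathsf G$, of bounded degree and with coefficients $O(|\n|^C)$. The product of the nonzero roots is, up to sign, the last nonzero coefficient. Each root is $O(|\n|)$, so Assumption \ref{A1} gives the bound for $\sigma$.

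Let $k':=k+lk_*$. If $\sigma=0$, then $g(0;(\sigma,k'))=-|\eta|^2$. Otherwise this number is affine in $l$ with slope $-2\sigma|k_*|$, so its modulus exceeds $1$ unless $|l|\le C|\n|^C$. For such $l$ we write it as $(\sigma-k_1'-|k'|)(\sigma-k_1'+|k'|)$. Each factor is the time frequency of a word of length $n+1$ and size $O(|\n|^C)$, and the first part applies.
\end{proof}

We now set
\[
\lambda:=\eps^{1/5}\,,\quad \tau_1:=\tau_*+\lambda^3\,,\quad \delta:=\tau_1-\tau+\lambda^2\,,\quad
\rho:=\big(\delta+\sin^2(\pi\theta/\Theta)\big)^{1/2}\,,
\]
and work on $0\le\tau\le\tau_1$, where $\lambda\le\rho\le C$. In Part I, $t$ and $\tau$ are independent variables, and $\p_t=\p_t^\flat+\eps\p_\tau$. The sign $\flat$ on an operator means that $\tau$ is frozen.

\begin{defn}
The class $S^m_j$ consists of the real $\eps$-dependent functions
\[
f=\sum_{\n\in\cK^n}f_\n(\tau,\theta)\,{\rm e}^{i(\sigma t+\eta\cdot y)}\,,
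\]
where $n$ is independent of $\eps$, ${\rm e}^{-ik_1\theta}f_\n$ is $\Theta$-periodic, and for all $r,l,A$ and all $\kappa>0$,
\begin{equation}\label{symb}
|\p_\tau^r\p_\theta^lf_\n|\le C\,\lambda^{m-\kappa}\,\delta^{-r}\,\rho^{-j-l}\,|\n|^{-A}\,.
\end{equation}
We write $S^m:=S^m_0$. The class $\cB^m$ consists of the real sums $\sum_\n f_\n(\tau)\,{\rm e}^{i\nu_\n\cdot(t,\xi,y)}$ that satisfy \eqref{symb} with $j=l=0$. Such a sum is a {\rm free wave} if its frequencies are oscillating and belong to $\cK$. The class $\cD^m$ consists of the Cauchy data that are $O(\lambda^{m-\kappa})$ in every $C^l(\T)$, for every $\kappa>0$.
\end{defn}

Each $f\in S^m_j$ splits into an oscillating, a glancing and a planar part. We solve linear equations word by word and take real parts without further mention. Elements of $\cB^m$ are regarded as elements of $S^m$ by substituting $\xi=h_0$. A free wave is the same as a sum $\sum_{\omega\ne\omega_*}f_\omega(\tau,\omega\cdot x-t)$ of mean zero plane waves on $\T$ whose $\tau$-derivatives obey the corresponding bounds in every $C^l$, uniformly in $\omega$. We shall constantly use the rules
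\begin{equation}\label{rules}
\begin{gathered}
\eps\in S^5\,,\qquad S^m_j\,S^{m'}_{j'}\subset S^{m+m'}_{j+j'}\,,\qquad S^m_j\subset S^m_{j+1}\subset S^{m-1}_j\,,\\
\p_zS^m_j\subset S^m_j\,,\qquad \eps\p_\tau S^m_j\subset S^{m+3}_j\,,\qquad\p_\theta S^m_j\subset S^m_{j+1}\,.
\end{gathered}
\end{equation}
By Lemma \ref{lemdiv}, $\p_t^\flat$ is invertible on oscillating elements. Integration from $0$ to $\tau$ preserves $S^m$, since $\rho$ decreases with $\tau$. Integration in $\theta$ over a bounded interval turns the bounds of $S^m_1$ into those of $S^m$, since $\int_0^\Theta\rho^{-1}{\rm d}\theta\le C|\log\lambda|$.

\subsection{The leading profile}

For $\omega\neq\omega_*$, let $a_\omega(\tau,\theta)$ solve the Burgers equation
\begin{equation}\label{burgers}
2\,\p_\tau a_\omega=c_\omega\,\p_\theta a_\omega\,,\qquad
c_\omega:=\gamma(\omega)\,a_\omega+\bar\phi_1\,g'({\rm d}t;\hat\omega)\,,\qquad a_\omega|_{\tau=0}=F'_\omega\,.
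\end{equation}
By Assumption \ref{A2} and the method of characteristics, the $a_\omega$ are bounded in every $C^l$, uniformly in $\omega$, on an interval $[0,\tau_2]$ with $\tau_2>\tau_*$. Let $F_\omega(\tau,\theta)$ be their mean zero primitives. We define
\[
B_1:=\bar\phi_1t+\sum_{\omega\ne\omega_*}F_\omega(\tau,\omega\cdot x-t)\,,\qquad
\chi_0:=F_{\omega_*}-\tfrac14\,\tau\gamma\,a^2\,,
\]
so that $\p_\theta\chi_0=J_0\,a$. We let $H_1$ be the free wave such that $2\,\p_t^\flat H_1=\gamma_0\bar\phi_1-\ell({\rm d}^\flat B_1)$.

\begin{defn}\label{adm}
An ansatz is {\rm admissible} if
\[
{\rm d}(B-\eps B_1)\in\cB^{10}\,,\qquad v-\eps a\in S^{10}\,,\qquad\chi-\eps\chi_0\in S^{10}\,,\qquad q\in S^{10}_2\,,
\]
and $H-\eps H_1$ is the sum of a planar element of $S^5$ and an element of $S^7$. A triple $(R_1,R_2,R_3)$ has {\rm order} $m$ if it belongs to $S^{m-3}\times S^m\times S^m_1$.
\end{defn}

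The goal of Part I is the following result.

\begin{theo}\label{thmapp}
For every $M$ there is an admissible ansatz such that, for all $j$, the derivatives of order $j$ of $R_0,\dots,R_3$ are $O(\lambda^{M-j})$ on $0\le\eps t\le\tau_1$.
\end{theo}

For an admissible ansatz, $p$ and $H$ have size $\lambda^{5-\kappa}$. In Part I we therefore replace $g(p)$, and the derivatives of $B$ at $h_0+H$, by their Taylor polynomials in $p$ and $H$ of degree $M+5$. This changes the residuals by less than what Theorem \ref{thmapp} allows. The residuals $R_1,R_2,R_3$ then depend polynomially on the ansatz, and \eqref{rules} applies to them.

We use the notation
\[
Q(f,\tilde f):=g'({\rm d}^\flat f):(\p^\flat)^2\tilde f\,,\qquad
Q_*f:=g'({\rm d}\xi):(\p^\flat)^2f\,,\qquad L:=2\,\p_\tau(\p^\flat_t-\p_\xi)\,.
\]
Two null covectors with a null sum are collinear. Hence
\begin{equation}\label{coll}
\text{a product of two free waves has null frequencies only in the terms with equal $\omega$.}
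\end{equation}
Since planar frequencies are null, the only planar frequency in such a product is $0$.

\begin{lem}\label{lemstart}
There is an admissible ansatz with $R_0\in\cD^{10}$, $R_1\in S^{10}$ and $R_2,R_3\in S^{15}$.
\end{lem}

\begin{proof}
We take $B=\eps B_1+\eps^2B_2$, $H=\eps H_1$, $v=\eps a+\eps^2w$, $\chi=\eps\chi_0+\eps^2\psi$ and $q=0$, where $B_2,w,\psi$ have smooth coefficients independent of $\eps$. Then $R_0\in\cD^{10}$. The term of order $\eps$ in $R_1$ is that of $2\p_th+\ell(p)$, which vanishes by the choice of $h_0$ and $H_1$. Modulo $S^{15}$,
\begin{align*}
R_2&=\eps^2\big(\Box^\flat B_2+LB_1+Q(B_1,B_1)\big)+\eps^2\big(\Box_z^\flat\psi-2\,\p_t^\flat w+a\,Q_*B_1\big)\,,\\
R_3&=\eps^2\big(\p_\theta\psi-J_0\,w+a'H_1\big)\,.
\end{align*}
By \eqref{coll} and \eqref{burgers}, $LB_1+Q(B_1,B_1)$ has no null frequency. Lemma \ref{lemdiv} thus provides $B_2$ that cancels the first bracket. Let $Y$ be the free wave with $2\,\p_t^\flat Y=Q_*B_1$. Since $\Box_z^\flat=2\,\p_t^\flat\p_\xi$ on free waves, the other two brackets vanish for
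\[
\psi:=\chi_0\,Y-a\,H_1\,,\qquad w:=a\,Y+\chi_0\,\p_\xi Y-a\,\p_\xi H_1\,.\qedhere
\]
\end{proof}

\section{Analysis of the linearized profile equations}\label{s3}

\subsection{Oscillating terms}

Let $(f_2,f_3)\in S^m\times S^m_1$, and let $f_{2,\sigma\eta}$, $f_{3,\sigma\eta}$ be the total coefficients of ${\rm e}^{i(\sigma t+\eta\cdot y)}$. We let $\Res(f_2,f_3)$ be the sum of exponentials whose coefficient at $(\sigma,k_1,\eta)\in\cK$, $\sigma\ne0$, is
\begin{equation}\label{defRes}
\frac1\Theta\int_0^\Theta{\rm e}^{-ik_1h_0}\,\big(J_0\,f_{2,\sigma\eta}-2i\sigma f_{3,\sigma\eta}\big)\,{\rm d}\theta\,.
\end{equation}
A word $\n$ can contribute only for $k_1=k_1^\sharp:=(\sigma^2-|\eta|^2)/(2\sigma)$, and $|k_1^\sharp|\le C|\n|^C$ by Lemma \ref{lemdiv}. Hence $\Res(f_2,f_3)$ is a free wave in $\cB^m$.

For $f\in\cB^m$, the identity $J_0=\p_\theta h_0$ shows that $\Res(f,0)$ is the part of $f$ with oscillating null frequencies. Since $aJ_0$ and $a'$ have mean zero,
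\begin{equation}\label{Reszero}
\Res(a\,f,a'\tilde f)=0\quad\text{for all free waves }f,\tilde f\,.
\end{equation}

\begin{prop}\label{proposc}
If $(f_2,f_3)\in S^m\times S^m_1$ is oscillating and $\Res(f_2,f_3)=0$, there are $\psi,w\in S^m$ such that
\[
\Box_z^\flat\psi-2\,\p_t^\flat w=f_2\,,\qquad\p_\theta\psi-J_0\,w=f_3\,.
\]
\end{prop}

\begin{proof}
Fix a word. The first equation gives $2i\sigma w=(|\eta|^2-\sigma^2)\psi-f_2$, and the second becomes
\[
\p_\theta\big({\rm e}^{-ik_1^\sharp h_0}\psi\big)=f:={\rm e}^{-ik_1^\sharp h_0}\Big(f_3-\frac{J_0f_2}{2i\sigma}\Big)\,.
\]
We have $f(\theta+\Theta)=\varsigma f(\theta)$ with $\varsigma:={\rm e}^{i(k_1-k_1^\sharp)\Theta}$, and we need a primitive with the same property.

If $\varsigma\neq1$, we take $(\varsigma-1)^{-1}\int_\theta^{\theta+\Theta}f$. For all $l\in\Z$ we have $2\sigma(k_1^\sharp-k_1-l|k_*|)=g(0;(\sigma,k+lk_*))$. Lemma \ref{lemdiv} therefore gives $|\varsigma-1|\ge c\,|\n|^{-C}$.

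If $\varsigma=1$, we subtract from $f_2$ the contribution of the word to \eqref{defRes}, multiplied by ${\rm e}^{ik_1^\sharp h_0}$. These subtractions add up to $\Res(f_2,f_3)=0$. Now $f$ has mean zero, and we take $\int_0^\theta f$.

In both cases $f$ obeys the bounds of $S^m_1$, so $\psi$ and $w$ obey those of $S^m$. All divisors cost powers of $|\n|$, which \eqref{symb} absorbs.
\end{proof}

\subsection{Planar terms}

\begin{prop}\label{proppla}
Let $(f_1,f_2,f_3)\in S^{m-5}\times S^m\times S_1^{m-5}$ be planar, and let $(\psi^0(\theta),u^0)\in\cD^{m-5}$ with $u^0$ constant. There are planar $H\in S^{m-10}$ and $w,\psi,u\in S^{m-5}$, with $u$ independent of $\theta$ and $(\psi,u)|_{\tau=0}=(\psi^0,u^0)$, such that
\[
2\eps\,\p_\tau H+\gamma w+\gamma_0u=f_1\,,\qquad\eps\,\p_\tau(u-2w)=f_2\,,\qquad\p_\theta\psi-J_0w+\eps a'H=f_3\,.
\]
\end{prop}

\begin{proof}
Define $\tilde w\in S^{m-5}$ and $\tilde H\in S^{m-10}$ by
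\[
2\eps\p_\tau\tilde w=-f_2\,,\quad 2\eps\p_\tau\tilde H=f_1-\gamma\tilde w\,,\qquad
(\tilde w,\tilde H)|_{\tau=0}=(\p_\theta\psi^0-f_3|_{\tau=0}-u^0/2\,,\,0)\,.
\]
For any $u(\tau)$, the first two equations hold with $w:=\tilde w+u/2$ and $H:=\tilde H-\frac{\gamma+2\gamma_0}{4\eps}\int_0^\tau u$. The third has a periodic solution $\psi$ exactly when
\[
u=-\frac2\Theta\int_0^\Theta(f_3+J_0\tilde w-\eps a'\tilde H)\,{\rm d}\theta\,.
\]
This defines $u\in S^{m-5}$, with $u(0)=u^0$. We obtain $\psi$ by integrating in $\theta$ from $\psi(\tau,0):=\psi^0(0)$.
\end{proof}

\subsection{Glancing terms}

\begin{prop}\label{propgla}
Let $(f_1,f_2,f_3)$ be glancing and of order $m$. There are glancing $H\in S^{m-6}$, $w\in S^{m-2}_1$, $\psi\in S^m$ and $q\in S^{m-3}_2$ such that, up to a triple of order $m+2$,
\begin{equation}\label{gla}
\begin{gathered}
2\eps\,\p_\tau H+\gamma w-J_0\,q=f_1\,,\qquad-\Delta_y\psi-2\eps\,\p_\tau w+\eps a'q=f_2\,,\\
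\p_\theta\psi-J_0w+\eps a'H=f_3\,.
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
We replace $J_0$ by $\tilde J:=J_0+\lambda^3b$. The resulting error $\lambda^3b\,(q,0,w)$ has order $m+1$, and a second application of the construction reduces it to order $m+2$. It thus suffices to solve the modified system up to terms of arbitrarily high order. By Assumption \ref{A2},
\[
\tilde J\ge0\,,\qquad\tilde J+\lambda^2\asymp\rho^2\,,\qquad|\p_\tau^r\p_\theta^l\tilde J|\le C\,\delta^{-r}\rho^{2-l}\,.
\]

\step{Step 1: outside the layer $\rho\asymp\lambda$.}
Let $\zeta_0$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The cutoffs $\zeta_0(\rho/(R\lambda))$ are bounded in $S^0$ uniformly in $R\ge1$. Let $\zeta$ be one of them, with $R$ so large that $\zeta/\tilde J\in S^0_2$.

Let $\Sigma_j:=S_j^{m-3+j}\times S_j^{m+j}\times S_{j+1}^{m+j}$. These are the triples of order $m$ with an extra factor $(\lambda/\rho)^j$. For a source in $\Sigma_j$ we take $H=0$ and
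\[
q=-\frac{\zeta f_1}{\tilde J}\in S^{m-3+j}_{j+2}\,,\qquad
\psi=\frac{f_2-\eps a'q}{|\eta|^2}\in S^{m+j}_j\,,\qquad
w=\zeta\,\frac{\p_\theta\psi-f_3}{\tilde J}\in S^{m+j}_{j+3}\,.
\]
The error is $(\gamma w,-2\eps\p_\tau w,0)$ plus a triple of order $m$ supported in $\rho\le2R\lambda$. It belongs to $\Sigma_{j+3}$.

We iterate from $j=0$ and add the results by Borel's method: the $i$-th one is multiplied by $\zeta_0(\rho/(R_i\lambda))$, where $R_i\to\infty$ fast enough. The $R_i$ can be chosen independently of $\eps$ and $\n$, since \eqref{symb} amounts to countably many seminorms. We are left with a source in $\bigcap_j\Sigma_j$.

\step{Step 2: reduction to a Goursat problem.}
Discarding terms that are $O(\lambda^\infty)$, we may assume that the source is supported in $|\theta|\le\theta_0/2$, $\tau\ge2\tau_*/3$. We fix a word and set
\[
\tau=\tau_1+\lambda^2T\,,\qquad\theta=\lambda X\,,\qquad
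\hat J:=\lambda^{-2}\tilde J=\lambda^{-2}\big(1-\tau_*b(\lambda X)\big)-T\,b(\lambda X)\,.
\]
We work on the rectangle $\tau_*/2\le\tau\le\tau_1$, $|\theta|\le\theta_0$. There $T\le0$, $b\ge c$ and $\hat J\asymp|T|+X^2$, and the derivatives of $\hat J$ grow at most polynomially, uniformly in $\lambda$. On this rectangle, the bounds of $\bigcap_jS^j_j$ say that all Schwartz seminorms in $(T,X)$ are $O(\lambda^{-\kappa}|\n|^{-A})$ for all $\kappa,A$. We call such functions rapidly decreasing.

We take $q=0$. We divide $(H,w,\psi)$ by $(\lambda^{m-6},\lambda^{m-3},\lambda^m)$ and $(f_1,f_2,f_3)$ by $(\lambda^{m-3},\lambda^m,\lambda^{m-1})$, and keep the same names. With $E:=|\eta|^2/2$, the system reads
\[
2H_T+\gamma w=f_1\,,\qquad2E\psi-2w_T=f_2\,,\qquad\psi_X-\hat Jw+a'H=f_3\,,
\]
with rapidly decreasing sources. The first two equations define $w$ and $\psi$. The third becomes
\[
H_{TTX}=E\,(\hat JH_T+b\,H)+f\,,
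\]
where $f$ is rapidly decreasing and has the same support restriction as the sources. Since $\hat J_T=-b$, we solve the Goursat problem
\begin{equation}\label{goursat}
U_{TX}=E\,\hat J\,U+f_T\,,\qquad U=0\ \text{ on }\{\tau=\tau_*/2\}\cup\{\theta=\theta_0\}\,,
\end{equation}
and define $H$ by $H_{TT}=U$, with $H=H_T=0$ at $\tau=\tau_*/2$. The solution vanishes near $\tau=\tau_*/2$, and we extend it by zero to earlier times.

Suppose that $U$ is rapidly decreasing. Then so are $H,w,\psi$. Cutting them off near $|\theta|=\theta_0$ creates errors $O(\lambda^\infty)$, and undoing the scaling gives the stated classes.

\step{Step 3: decay of $U$.}
Each bound below depends on finitely many seminorms of $f$, and polynomially on $E$. This suffices, by linearity and because $c\le E\le C|\n|^2$. With $U_k:=\p_T^kU$, equation \eqref{goursat} gives
\begin{equation}\label{flux}
\p_X(U_{k+1}^2)=E\,\p_T\big(\hat JU_k^2-2k\,b\,U_{k-1}U_k\big)+(2k+1)E\,b\,U_k^2+2\,U_{k+1}\,\p_T^{k+1}f\,.
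\end{equation}
Integrating the case $k=0$ over $T\le T_1$, $X\ge X_1$, we get
\[
\|U_1(\cdot,X_1)\|_{L^2(T\le T_1)}\le2\int_{X\ge X_1}\|f_T(\cdot,X)\|_{L^2(T\le T_1)}\,{\rm d}X\,.
\]
Hence $U$ is bounded, and decays faster than any power as $T\to-\infty$ or $X\to+\infty$. We then integrate \eqref{goursat} and its derivatives in $X$ or in $T$. By induction, every derivative of $U$ has the same decay, with at most polynomial growth as $X\to-\infty$.

It remains to treat $X\le-1$, where $\hat J\ge c$. Let $I_k(X):=\int_{-\infty}^0U_k^2\,{\rm d}T$. Then \eqref{flux} yields
\[
I_{k+1}'\ge E\,\hat J\big(\tfrac12U_k^2-Ck^2U_{k-1}^2\big)\big|_{T=0}+c\,I_k-2\,\|\p_T^{k+1}f\|_{L^2_T}\,I_{k+1}^{1/2}\,.
\]
Integrating from $X$ to $-1$ shows, by induction on $k\ge0$, that $I_{k+1}$ and $\int_{X\le-1}\hat JU_k^2|_{T=0}\,{\rm d}X$ are bounded. For $k\ge2$, the interpolation inequality $I_1\le C\,I_0^{1-1/k}I_k^{1/k}$ on the half-line then gives
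\[
I_1'\ge c\,I_1^{k/(k-1)}-C\,|X|^{-k}\,.
\]
Comparing with a large multiple of $|X|^{1-k}$, as $X$ decreases from $-1$, we get $I_1\le C|X|^{1-k}$ for every $k$. Interpolation with the bounds already obtained for the derivatives shows that $U_1$, and therefore $U$, is rapidly decreasing.
\end{proof}

\section{Construction of correctors and proof of Theorem \ref{thmapp}}\label{s4}

The admissible ans\"atze form an affine space. The effect of a correction $(\dot B,\dot H,\dot v,\dot\chi,\dot q)$ is the mean of the differential along a segment. It is thus enough to evaluate the differentials at an arbitrary admissible ansatz. They are
\begin{align*}
\dot p&={\rm d}\dot B+\dot H\,(\p_\xi{\rm d}B+{\rm d}_zv)+{\rm d}_z\dot\chi+H\,{\rm d}_z\dot v+\dot v\,N_0\,,\\
\dot R_1&=({\rm d}g(p)\cdot\dot p):N\otimes N-2\,g(p;N,{\rm d}_z\dot H)-J\dot q-q\,\p_\theta\dot H\,,\\
\dot R_2&=({\rm d}g(p)\cdot\dot p):Z+g(p):\big(\p^2\dot B+\dot H(\p_\xi\p^2B+\p_z^2v)+\p_z^2\dot\chi+H\p_z^2\dot v\big)\\
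&\qquad+2\,g(p;N_0,{\rm d}_z\dot v)+\dot q\,\p_\theta v+q\,\p_\theta\dot v\,,\\
\dot R_3&=\p_\theta\dot\chi-J_0\dot v+\dot H\,\p_\theta v+H\,\p_\theta\dot v\,,\\
\dot\phi^{\rm app}&=\dot B+\dot\chi+H\dot v-J^{-1}R_3\,\dot H\,.
\end{align*}
The last formula is only used near $\tau=0$, where $\delta,\rho,J\asymp1$. Note that $g(0;{\rm d}\xi,{\rm d}_zf)=-\p_tf$. By admissibility,
\begin{equation}\label{back}
\begin{gathered}
H,\ N-{\rm d}\xi,\ N_0-{\rm d}\xi\in S^5\,,\qquad J-J_0\in S^5_1\,,\qquad \p_\theta v-\eps a',\ R_3\in S^{10}_1\,,\\
p-\eps({\rm d}^\flat B_1+a\,{\rm d}\xi)\,,\quad Z-\eps(\p^\flat)^2B_1\,,\quad{\rm d}_zv\,,\quad\Box B\quad\text{belong to }S^{10}\,.
\end{gathered}
\end{equation}
All the error terms below follow from \eqref{back} and \eqref{rules}. Modulo $S^{15}$, the total coefficient of $\dot H$ in $\dot R_2$ is
\[
\Xi:=\p_\xi\Box B+\Box_zv+\eps^2\,\p_\xi Q(B_1,B_1)+\eps^2a\,Q_*\p_\xi B_1\in S^{10}\,.
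\]
The planar part of $\Xi$ belongs to $S^{13}$. Indeed the planar parts of the first two terms contain a factor $\eps\p_\tau$, the third term has no planar part by \eqref{coll}, and the fourth is oscillating.

\step{Step 1: removing an oscillating term from $R_1$.}
Let $f\in S^n$ be oscillating, with $n\ge10$. We take $\dot H:=-\frac12(\p_t^\flat)^{-1}f\in S^n$. Then
\[
\dot R_1+f\in S^{n+3}\,,\qquad\dot R_2\in S^{n+10}\,,\qquad\dot R_3-\eps a'\dot H\in S_1^{n+10}\,,\qquad\dot R_0\in\cD^{n+10}\,.
\]

\step{Step 2: planar corrections at level $m\ge15$.}
Given $(f_1,f_2,f_3)$ and $(\psi^0,u^0)$ as in Proposition \ref{proppla}, let $(\dot H,\dot v,\dot\chi,u)$ be the solution found there, and let $\dot B:=\int_0^tu(\eps t')\,{\rm d}t'$. The first equation of that proposition gives $\p_t\dot H\in S^{m-5}$. Moreover $\p_t(\dot v,\dot\chi,u)\in S^{m-2}$ and $\p_t^2\dot\chi\in S^{m+1}$. Therefore
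\begin{align*}
\dot R_1&=f_1+\eps\dot H\,\ell(\p_\xi{\rm d}^\flat B_1)&&\text{modulo }S^{m-3}\,,\\
\dot R_2&=f_2+\Xi\,\dot H+\eps\,g'(u\,{\rm d}t+\dot v\,{\rm d}\xi):(\p^\flat)^2B_1&&\text{modulo }S^{m+1}\,,\\
\dot R_3&=f_3&&\text{modulo }S^m_1\,.
\end{align*}
The last terms in the first two lines are oscillating. We remove the first of them by Step 1 with $n=m-5$. Altogether, $(R_1,R_2,R_3)$ changes by $(f_1,f_2,f_3)$ plus a triple of order $m$ whose second component has its planar part in $S^{m+1}$. The change in $R_0$ is $(\psi^0(\xi),u^0)$ modulo $\cD^m$.

\step{Step 3: corrections by free waves at level $m\ge15$.}
Let $f=\sum f_\omega\in\cB^m$ be a free wave. For $\omega\neq\omega_*$ we solve the linearization of \eqref{burgers},
\[
-2\,\p_\tau\dot a_\omega+\p_\theta(c_\omega\,\dot a_\omega)=\eps^{-1}f_\omega\,,
\]
with mean zero initial values that are $O(\lambda^{m-5-\kappa})$ in every $C^l$, uniformly in $\omega$. The transport estimates are uniform in $\omega$. The mean zero primitives of the $\dot a_\omega$ thus add up to a free wave $\dot B$ with $\dot B,\p_\tau\dot B\in\cB^{m-5}$. We add $\dot B$ to $B$, and remove $\ell({\rm d}^\flat\dot B)$ from $R_1$ by Step 1. The corresponding $\dot H$ is a free wave. Then $\dot R_1\in S^{m-2}$, and modulo $S^{m+3}\times S_1^{m+3}$,
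\[
(\dot R_2,\dot R_3)=\eps\,\big(L\dot B+Q(\dot B,B_1)+Q(B_1,\dot B)+a\,Q_*\dot B\,,\ a'\dot H\big)\,.
\]
By \eqref{coll}, the part of $\eps(L\dot B+Q(\dot B,B_1)+Q(B_1,\dot B))$ with null frequencies is exactly $f$. In view of \eqref{Reszero}, the right-hand side lies in $S^m\times S^m$, has no planar part, and is mapped to $f$ by $\Res$. The change in $R_0$ is $(\dot B,\p_t^\flat\dot B)|_{t=\tau=0}$ modulo $\cD^m$.

\step{Step 4: the remaining oscillating terms and the glancing terms.}
For $m\ge15$, let $(\dot\chi,\dot v)$ be given by Proposition \ref{proposc}. Then $(\dot R_1,\dot R_2,\dot R_3)=(0,f_2,f_3)$ up to order $m+3$.

For $m\ge13$, let $(\dot H,\dot v,\dot\chi,\dot q)$ be given by Proposition \ref{propgla}. This correction preserves admissibility, since $\dot H\in S^7$, $\dot v\in S^{m-3}\subset S^{10}$ and $\dot q\in S^{10}_2$. The largest terms left out of \eqref{gla} are
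\begin{itemize}
\item in $\dot R_1$, those in $S^5S^{m-6}$ and $S^5_1S^{m-3}_2$, which lie in $S^{m-1}$;
\item in $\dot R_2$, those in $S^5S^{m-3}\subset S^{m+2}$;
\item in $\dot R_3$, the term $H\,\p_\theta\dot v\in S_1^{m+2}$.
\end{itemize}
Hence $(\dot R_1,\dot R_2,\dot R_3)=(f_1,f_2,f_3)$ up to order $m+2$. In both cases $\dot R_0\in\cD^m$.

\step{Step 5: conclusion.}
We prove the following statement for all $m\ge15$.
\begin{description}
\item[$({\bf H}_m)$] There is an admissible ansatz such that $(R_1,R_2,R_3)$ has order $m$ and $R_0\in\cD^{m-5}$.
\end{description}
Start from Lemma \ref{lemstart}. We remove the oscillating part of $R_1\in S^{10}$ by Step 1, its glancing part by Step 4 at level $13$, and its planar part by Step 2 at level $15$. This gives $({\bf H}_{15})$.

Assume $({\bf H}_m)$. The solution to the linear wave equation with data $-R_0$ is the sum of $\psi^0(\xi)+u^0t$ and a free wave. We proceed in three stages.

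First, we apply Step 2 at level $m$ with this $(\psi^0,u^0)$, to cancel the planar part of $R_2$. The residuals still have order $m$, and the planar part of $R_2$ is now in $S^{m+1}$.

Second, we apply Step 3 with $f=-\Res(R_2,R_3)$ and with the above free wave as initial value. The two properties just obtained persist. In addition $R_0\in\cD^m$, and up to order $m+3$ the oscillating part of $(R_2,R_3)$ satisfies the hypothesis of Proposition \ref{proposc}.

Third, we remove what is left at order $m$. Step 4 removes the oscillating part of $(R_2,R_3)$ and all glancing parts. Step 1 with $n=m-3$ removes the oscillating part of $R_1$. Step 2 at level $m+2$, with zero initial values, removes the planar part of $(R_1,0,R_3)$. Each of these creates errors of order $m+2$ and changes $R_0$ by an element of $\cD^m$.

This proves $({\bf H}_{m+1})$. Theorem \ref{thmapp} follows by taking $m\ge M+4$.\qed

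\part{Exact solutions}

\section{Proof of Theorem \ref{main}}\label{s5}

\subsection{Properties of the approximate solutions}

We take the ansatz of Theorem \ref{thmapp} and set $\tau=\eps t$. On functions of $(t,\theta,y)$, the symbol $\p$ now stands for all first order derivatives. Definition \ref{adm} and \eqref{back} give
\begin{equation}\label{basic}
\begin{gathered}
J=J_0+O(\eps^{3/4})\,,\qquad\p_\theta J=O(1)\,,\qquad|q|+|\p q|=o(\eps)\,,\\
|\p_tJ+\eps b|+|\p_\theta p-\eps a'{\rm d}\xi|\le C\eps|J_0|+o(\eps)\,.
\end{gathered}
\end{equation}
For $\p_tJ$ we have used $\p_\theta H_1=J_0\,\p_\xi H_1$ and ${\rm d}_z(H-\eps H_1)\in S^7$. The leading terms do not depend on $M$. Hence there is $C_0$, {\sl independent of $M$}, such that for small $\eps$:
\begin{description}
\item[(P1)] $|p|+|\p p|+|{\rm d}_zh|+|\p\,{\rm d}_zh|\le C_0\,\eps$ and $J\le C_0$.
\item[(P2)] Wherever $J\le1/C_0$, we have $|\theta|\le\theta_0$ modulo $\Theta$, $\p_tJ\le-\eps/C_0$ and $|\p_\theta p|\ge\eps/C_0$.
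\end{description}
Also, the derivatives of any fixed order $j$ of $p$, $h-\theta$ and $q$ are bounded by $\eps^{-j-1}$ for small $\eps$.

Let $\mu(t):=\min_\T J(t,\cdot)$. Since $\min J_0=1-\tau/\tau_*$, \eqref{basic} shows that $\mu<0$ when $\tau=\tau_1$. Given $K\ge2$, there is thus a first time $t_1$ at which $\mu=\eps^K$. By \eqref{basic}, (P1) and (P2),
\begin{equation}\label{t1}
\eps\,t_1=\tau_*+O(\eps^{3/4})\,,\qquad\mu(t)\asymp\eps^K+\eps\,(t_1-t)\quad\text{on }[0,t_1]\,.
\end{equation}

\subsection{The exact solution up to the time $t_1$}

We define symmetric matrices $A^\alpha(p)$ by means of the energy-momentum tensor:
\[
\langle A^\alpha(p)\,\nu_\alpha\,U,U\rangle:=2\,g(p;\nu,U)\,g(p;{\rm d}t,U)-g(p;\nu,{\rm d}t)\,g(p;U)\,.
\]
Then $A^t$ is positive definite. For any covector field $p$,
\begin{equation}\label{sym}
\langle A^\alpha(p)D_\alpha p,U\rangle=\big(g(p):Dp\big)\,g(p;{\rm d}t,U)+g^{\alpha\alpha'}U_{\alpha'}\,g^{t\beta}\,(D_\alpha p_\beta-D_\beta p_\alpha)\,.
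\end{equation}
In particular $p={\rm d}\phi$ solves the symmetric hyperbolic system $A^\alpha(p)D_\alpha p=0$.

If $N$ is null for $g(p)$ and close to ${\rm d}\xi$, then $A^\alpha N_\alpha$ is negative semidefinite with kernel $\R N$. Indeed, take an orthonormal frame in which ${\rm d}t$ and $N$ are positive multiples of $(1,0,0)$ and $(-1,1,0)$. In this frame the form is a positive multiple of $-(U_0+U_1)^2-|U'|^2$.

Let $p^{\rm app}$ be the field $p$ of the ansatz, viewed as a function of $(z,\xi)$ for $t\le t_1$.

\begin{lem}\label{lemerr}
Given $K$ and $n$, for $M$ large and then $\eps$ small, we have $T_\eps>t_1$ and
\[
\|{\rm d}\phi-p^{\rm app}\|_{C^n([0,t_1]\times\T)}\le\eps^n\,.
\]
\end{lem}

\begin{proof}
Fix $k>n+d+2$. The exponents $C$ below depend on $k$ and $K$, but not on $M$. We have $|Dp^{\rm app}|\le C\eps/\mu$ and $|D^jp^{\rm app}|\le\eps^{-C}$ for $j\le k+1$. Let $W:={\rm d}\phi-p^{\rm app}$ and $f:=A^\alpha(p^{\rm app})D_\alpha p^{\rm app}$. By \eqref{ident} and \eqref{sym}, $f$ and $W|_{t=0}$ are $O(\eps^{M/5-C})$ in $C^k$.

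Choose a power $\hbar\le\eps^K$ of $\eps$ such that $\hbar^{j-1}|D^jp^{\rm app}|\le\eps$ for $2\le j\le k+1$. Let
\[
\|W\|_\hbar^2:=\sum_{|\beta|\le k}\hbar^{2|\beta|}\int_\T\langle A^t({\rm d}\phi)\,\p_{\xi,y}^\beta W,\p_{\xi,y}^\beta W\rangle\,.
\]
Assume that $\|W\|_{H^k}\le\eps$. We solve both systems for the time derivative, subtract, and apply $\p_{\xi,y}^\beta$. Apart from $f$, each lower order term is a product with at most $|\beta|+1$ derivatives. It contains a factor $W$ of order at most $|\beta|$ and at least one other differentiated factor. We estimate the highest factor $W$ in $L^2$. Any other factor of order $j\ge1$ is bounded by $C\hbar^{1-j}\eps/\mu$, and $\hbar\eps/\mu\le1$. The usual energy estimate thus gives
\[
\frac{\rm d}{{\rm d}t}\|W\|_\hbar\le C\,\frac\eps\mu\,\|W\|_\hbar+\eps^{M/5-C}\,.
\]
By \eqref{t1}, $\int_0^{t_1}\eps\mu^{-1}{\rm d}t\le C|\log\eps|$. Hence $\|W\|_{H^k}\le\eps^{M/5-C}$. For large $M$ this closes the continuity argument on $[0,t_1]$. Time derivatives are recovered from the equations, at the cost of a further factor $\eps^{-C}$.
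\end{proof}

\subsection{From the time $t_1$ to the singularity}

In this paragraph $\phi$ is an exact solution near $t=t_1$, and the hypersurfaces $\xi=h(z,\theta)$ are exactly characteristic, with $h-\theta$ defined on $\T$. We put $p:={\rm d}\phi(z,h)$ and define $J,N,\mu$ as before.

\begin{prop}\label{propend}
Given $C_0$, there is an integer $s$ with the following property. For each $C_1$ there is $K$ such that the following holds for small $\eps$. Assume that at time $t_1$, {\rm(P1)} and {\rm(P2)} hold, $\mu=\eps^K$, and all space-time derivatives of order at most $s$ of $(p,h-\theta)$ are bounded by $\eps^{-C_1}$. Then $T_\eps-t_1\asymp\eps^{K-1}$, and on $[t_1,T_\eps)$ we have $|{\rm d}\phi|\le C\eps$ and $\|\p^2\phi(t)\|_{L^\infty}\asymp(T_\eps-t)^{-1}$.
\end{prop}

\begin{proof}
Let $s\ge4$ be even. We work on the largest interval $[t_1,T)$ on which $\phi$ and $h$ are smooth, $J>0$, and
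\begin{equation}\label{boot}
|\p^\beta(p,h)(t)-\p^\beta(p,h)(t_1)|\le\eps^2\quad\text{for }|\beta|\le s/2+2\,.
\end{equation}
There (P1) and (P2) hold with $2C_0$, so $-\mu'\asymp\eps$ and $T-t_1\le C\eps^{K-1}$. In this proof $c$ and $C$ do not depend on $s$, $C_1$ or $K$. The letter $\Lambda$ denotes a negative power of $\eps$ that depends on $s$ and $C_1$, but not on $K$.

With $\cA:=A^\alpha(p)N_\alpha$, and with $l$ running over the variables $z$, the equations are
\begin{equation}\label{exact}
\mathcal F(p,h):=J\,A^l(p)\,\p_lp+\cA\,\p_\theta p=0\,,\qquad\p_th=\Phi(p,\nabla_yh)\,.
\end{equation}
The smooth function $\Phi$ is obtained by solving $g(p;N)=0$ for $\p_th$. Let $\Pi$ be the orthogonal projector on $\R N=\ker\cA$.

\step{Step 1: the energy.}
Fix a smooth, positive, $\Theta$-periodic function $\zeta(\theta)$ with $\zeta'>0$ on $[-\theta_0,\theta_0]$. For $|\beta|=s$, let
\[
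U_\beta:=\p^\beta p-J^{-1}\p^\beta h\,\p_\theta p\,,\qquad
\cN_\beta^2:=\int_\T\zeta J\,\langle A^tU_\beta,U_\beta\rangle+\eps^2J^{-1}|\p^\beta h|^2\,,
\]
\[
\cN^2:=1+\sum_{|\beta|=s}\cN_\beta^2+\sum_{|\beta|<s}\|\p^\beta(p,h-\theta)\|_{L^2}^2\,.
\]
By (P1), $\|J^{1/2}\p^\beta p\|_{L^2}\le C\cN_\beta$. We write $\cO$ for any term whose $L^2$ norm is at most $\Lambda\cN$, for instance $J\p^\beta p$. When \eqref{exact} is differentiated at most $s$ times, at most one factor in each product escapes \eqref{boot}. Hence any product in which each factor $p$ carries at most $s-1$ derivatives, and each factor $h$ at most $s$, is an $\cO$.

\step{Step 2: the equation for $U_\beta$.}
Reparametrizing $\theta$ shows that ${\rm d}\mathcal F\cdot(f\p_\theta p,fJ)=\p_\theta(f\mathcal F)=0$ for every function $f$. Thus ${\rm d}\mathcal F\cdot(\p^\beta p,\p^\beta h)={\rm d}\mathcal F\cdot(U_\beta,0)$. Applying $\p^\beta$ to $\mathcal F=0$ gives
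\begin{equation}\label{Ubeta}
JA^l\p_lU_\beta+\cA\,\p_\theta U_\beta=O(\eps)\,U_\beta-\sum_i\beta_i\,G_i+\cO\,,\qquad
G_i:=\p_iJ\,A^l\p_lp_i+\p_i\cA\,\p_\theta p_i\,.
\end{equation}
Here $i$ runs over all variables, $p_i:=\p^{\beta-e_i}p$, and the matrix $O(\eps)$ does not depend on $\beta$.

We claim that $\Pi G_i=\cO$. The first equation in \eqref{exact} implies $\Pi A^l\p_lp=0$. Applying $\p^{\beta-e_i}$ to this relation gives $\Pi A^l\p_lp_i=\cO$. Applying it to $\mathcal F=0$ gives $\cA\,\p_\theta p_i=\cO$, and so $(I-\Pi)\p_\theta p_i=\cO$. Finally $\Pi(\p_i\cA)\Pi=0$, because $\cA\Pi=\Pi\cA=0$. This proves the claim.

By (P1), $|{\rm d}_zJ|+|\p\cA|\le C\eps$. Since $J>0$ and $|\p_\theta^2J|\le\Lambda$, we also have $|\p_\theta J|\le\Lambda J^{1/2}$. Therefore
\begin{equation}\label{Gi}
|\langle G_i,U_\beta\rangle|\le(C\eps+\Lambda J^{1/2})\,|\p^sp|\,|(I-\Pi)U_\beta|+|\cO|\,|U_\beta|\,.
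\end{equation}

\step{Step 3: the energy estimate.}
We multiply \eqref{Ubeta} by $2\zeta U_\beta$ and integrate over $\T$. The matrix $\p_l(JA^l)+\p_\theta\cA$ is $O(\eps)$. Since $J\ge c$ outside $|\theta|\le\theta_0$, the weight contributes to the left-hand side the term
\[
-\int_\T\zeta'\,\langle\cA U_\beta,U_\beta\rangle\ge c\,\|(I-\Pi)U_\beta\|_{L^2}^2-C\cN^2\,.
\]
By Young's inequality, it absorbs the factor $(I-\Pi)U_\beta$ in \eqref{Gi}. We obtain
\[
\frac{\rm d}{{\rm d}t}\int_\T\zeta J\langle A^tU_\beta,U_\beta\rangle\le
C\frac\eps\mu\,\cN_\beta^2+\Big(C_s\frac{\eps^2}\mu+\Lambda\mu^{-1/2}\Big)\cN^2\,.
\]
The second equation in \eqref{exact} gives $(\p_t-\Phi_\eta\cdot\nabla_y)\p^\beta h=\Phi_p\cdot\p^\beta p+\cO$, where $\Phi_p,\Phi_\eta$ are the two partial gradients of $\Phi$. We multiply by $2\eps^2J^{-1}\p^\beta h$ and use $|{\rm d}_zJ|+|\nabla_y\Phi_\eta|\le C\eps$. This gives the same bound for the derivative of the second part of $\cN_\beta^2$. The derivative of the lower order part of $\cN^2$ is at most $\Lambda\mu^{-1/2}\cN^2$. Summing over $\beta$, and taking $\eps$ small in terms of $s$, we get
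\[
\cN'\le\big(C\eps\,\mu^{-1}+\Lambda\mu^{-1/2}\big)\,\cN\,.
\]
For large $K$ we have $\int\Lambda\mu^{-1/2}{\rm d}t\le\Lambda\eps^{K/2}\le1$. Also $\cN(t_1)\le\Lambda\eps^{-K/2}$. Hence there is an integer $A\ge1$, {\sl independent of $s$}, such that $\cN\le\Lambda\eps^{-K/2}(\eps^K/\mu)^A$. In particular,
\begin{equation}\label{top}
\|\p^s(p,h)\|_{L^2}\le\Lambda\,\mu^{-A-1}\,.
\end{equation}

\step{Step 4: conclusion.}
Let $|\beta|=s-j$ with $j\ge A+2$. We use Taylor's formula in time, \eqref{top}, and the inequality $t-t'\le C\mu(t')/\eps$:
\[
\|\p^\beta(p,h)(t)-\p^\beta(p,h)(t_1)\|_{L^2}\le\Lambda\,(t-t_1)+\Lambda\int_{t_1}^t\frac{(t-t')^{j-1}}{\mu(t')^{A+1}}\,{\rm d}t'\le\Lambda\,\eps^{K}\,.
\]
We fix $s$ such that $s-A-2\ge s/2+2+d$, and then take $K$ large. By Sobolev's inequality, \eqref{boot} holds with $\eps^3$ in place of $\eps^2$.

Suppose that $\mu$ has a positive limit at $T$. Then $\p^2\phi$ is bounded, so $\phi$ extends past $T$. As a function of $(z,\xi)$, $\theta$ solves the eikonal equation with bounded second derivatives, so it extends too by the method of characteristics. This contradicts the maximality of $T$.

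Thus $\mu\asymp\eps(T-t)$. By (P1) and (P2), $\|\p^2\phi\|_{L^\infty}=\|Dp\|_{L^\infty}\asymp\eps/\mu$. Hence $T=T_\eps$, and the proposition follows.
\end{proof}

\subsection{End of the proof}

We return to the ansatz and its coordinates $(t,\theta,y)$. It remains to replace the level sets of $\theta$ by exact characteristics. Let $\vartheta$ solve the eikonal equation $g({\rm d}\phi;D\vartheta)=0$ near $t=t_1$, with $\vartheta=\theta$ at $t=t_1$, on the branch where $D\vartheta$ is nearly parallel to ${\rm d}\xi$. Multiplied by $J$, this equation reads
\begin{equation}\label{eik}
J\,g({\rm d}\phi;{\rm d}_z\vartheta)+2\,\p_\theta\vartheta\ g({\rm d}\phi;N,{\rm d}_z\vartheta)+(\p_\theta\vartheta)^2\,\tilde q=0\,,\qquad
\tilde q:=J^{-1}g({\rm d}\phi;N)\,.
\end{equation}
Given $s$ and $K$, take $n$ and then $M$ large in Lemma \ref{lemerr}. Then ${\rm d}\phi(z,h)-p$ and $\tilde q-q$ are $O(\eps^2)$ at time $t_1$, together with their derivatives of order at most $s+2$.

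The derivative of \eqref{eik} with respect to $\p_t\vartheta$ is close to $-2$, however small $J$ may be. So \eqref{eik} determines all the derivatives of $\vartheta-\theta$ at time $t_1$. Those of order at most $s$ are bounded by a negative power of $\eps$ that depends only on $s$. Those of order at most $2$ are $O(|\tilde q|+|\p\tilde q|)$, which is $o(\eps)$ by \eqref{basic}.

We now take $\vartheta$ as a coordinate in place of $\theta$. This does not change $J$ at time $t_1$. Since $\p h$ and $\p^2h$ are bounded, it changes the quantities in (P1) and (P2) by $o(\eps)$. The hypotheses of Proposition \ref{propend} are therefore satisfied with $2C_0$, and with a constant $C_1$ that depends only on $s$.

We choose successively $s$, $K$, $n$, $M$, and then $\eps$ small. Proposition \ref{propend} and \eqref{t1} give $\eps T_\eps=\tau_*+O(\eps^{3/4})$ and the stated bounds on $[t_1,T_\eps)$. On $[0,t_1]$ we have $\mu\asymp\eps(T_\eps-t)$, and the bounds follow from Lemma \ref{lemerr}, (P1) and (P2). This proves Theorem \ref{main}.\qed

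\appendix
\section{Example: the isentropic Euler equations}\label{appA}

Consider on $\T$ the system
\begin{equation}\label{euler}
\p_t\varrho+{\rm div}(\varrho u)=0\,,\qquad\p_tu+u\cdot\nabla u+\varrho^{-1}\nabla P(\varrho)=0\,,\qquad
(\varrho,u)|_{t=0}=(1+\eps\varrho_0,\eps u_0)\,.
\end{equation}
The pressure law is smooth, with $P'(1)=1$. The data are smooth and $u_0$ is curl free. By a Galilean transformation we may assume $u_0=\nabla\phi_0$. Then $u=\nabla\phi$ and $\p_t\phi+\frac12|\nabla\phi|^2+\int_1^\varrho P'(r)\,{\rm d}r/r=0$, where
\[
\p_t^2\phi+2\,\nabla\phi\cdot\nabla\p_t\phi+(\nabla\phi\otimes\nabla\phi):\nabla^2\phi-P'(\varrho)\,\Delta\phi=0\,.
\]
This is of the form \eqref{eq} with $\phi_1=-\varrho_0$. Since $P'(\varrho)=1-P''(1)\,\p_t\phi+O(|{\rm d}\phi|^2)$, we find $\gamma(\omega)=-(2+P''(1))$. Theorem \ref{main} gives the following.

\begin{cor}
Let $d\ge2$, let Assumption \ref{A1} hold, and let $P''(1)\neq-2$, as is the case for every polytropic gas. For $(\varrho_0,u_0)$ in an open and dense set of smooth irrotational data, and for all small $\eps$, the solution to \eqref{euler} has a finite lifespan $T_\eps=\tau_*/\eps+O(\eps^{-1/4})$, where
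\[
\frac1{\tau_*}=\max_{\omega\in\Omega,\ \theta\in\R}\ \Big(-\frac{2+P''(1)}4\ \p_\theta\mathcal R_\omega(\varrho_0+\omega\cdot u_0)(\theta)\Big)\,.
\]
Up to that time $(\varrho-1,u)$ is $O(\eps)$, and $\|\nabla(\varrho,u)(t)\|_{L^\infty}\asymp(T_\eps-t)^{-1}$ as $t\to T_\eps$.
\end{cor}

We do not treat flows with vorticity or variable entropy. In that case \eqref{coll} no longer accounts for all the resonances. See \cite{TY} for work on shock-free periodic sound waves over a variable entropy in one dimension.

\end{document}
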